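\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\nin}{\par\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\UU}{{\mathbf U}}
\newcommand{\V}{{\mathbf V}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Mc}{{\mathcal M}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\Zc}{{\mathcal Z}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Ze}{Z_{\text{\rm \'et}}}
\newcommand{\Qp}{\overline{\mathbf Q}_p}
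\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\begin{document}
\title{Algebraicity of the zero locus of \'etale normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A family of homologically trivial cycles over a finitely generated field of characteristic zero has an \'etale Abel--Jacobi invariant at each point of the base. We prove that the points where this invariant vanishes form a Zariski closed subset. This is the \'etale counterpart, asked for by F.~Charles, of the algebraicity of the zero locus of an admissible normal function. As a consequence, the \'etale and the complex zero loci agree up to finitely many connected components, along which the normal function is constant.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bs\nin
Let $k$ be a finitely generated subfield of $\C$. Let $\pi:X\to S$ be a smooth projective morphism of smooth $k$-varieties, and $\xi\in{\rm CH}^i(X)$ a cycle which is homologous to zero on the geometric fibers. It defines an admissible normal function $\nu$ of $\HH:=R^{2i-1}\pi_*\Z(i)$, see \cite{Sa1}. (Cohomology of degree $2i-1$ is always taken modulo torsion.) The zero locus $Z:=\nu^{-1}(0)\subset S_\C$ is algebraic by \cite{BP}, \cite{KNU}, \cite{Sch}.
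\sk
The conjectures of Bloch and Beilinson predict that $Z$ is defined over $k$, and this is the problem studied in \cite{Ch}, \cite{Sa2}. They also predict which subset of $S$ it comes from. Each point $s$ of the scheme $S$ has an \'etale Abel--Jacobi invariant
$${\rm aj}(\xi_s)\in H^1\bigl(k(s),H^{2i-1}(X_{\bar s},\widehat\Z(i))\bigr),$$
and $Z$ should be the base change of
$$\Ze:=\{s\in S\mid{\rm aj}(\xi_s)=0\}.$$
This set is defined point by point and has no evident local structure. A priori it could have infinitely many isolated points. Charles \cite[\S1]{Ch} raised the problem of proving for it a counterpart of the algebraicity of $Z$. We solve this problem.
\ms\nin
{\bf Theorem~1.} {\it The set $\Ze$ is Zariski closed in $S$.}
\ms
There is no hypothesis on $\dim S$, on the codimension $i$, or on the monodromy. For algebraically trivial cycles the assertion follows from the Mordell--Weil theorem, which has no known analogue for general cycles. Charles \cite{Ch} studied the case where the invariant vanishes at {\it every} closed point. If $S$ is a curve and the geometric monodromy has perfect Lie algebra, the theorem of Cadoret and Tamagawa \cite{CT} controls the zeros of bounded degree over $k$.
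\sk
Together with the comparison arguments of \cite{Ch}, Theorem~1 gives the following.
\ms\nin
{\bf Corollary~1.} {\it A connected component of $Z$ and a connected component of $\Ze\otimes_k\C$ are either equal or disjoint. Hence the complex points at which exactly one of the two Abel--Jacobi invariants vanishes form a Zariski closed set. On a resolution of each irreducible component of this set, $\nu$ is constant and $\HH$ has a nonzero flat section.}
\ms
In particular, if $\HH$ has no nonzero flat section on any smooth curve mapping non-trivially to $S_\C$, then the two kernels differ at only finitely many points. We do not prove that they coincide, see Remark~(4.4)(ii).
\sk
Let $\UU\subset\HH_\Q$ be the unipotent part of the algebraic monodromy group of $\nu$, see (1.2). It is a variation of Hodge structure of weight $-1$. The main step toward Theorem~1 is the next assertion, which brings us back to abelian schemes.
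\ms\nin
{\bf Proposition~1.} {\it Assume that $k$ is a number field, that $S$ is geometrically connected, and that the closed points in $\Ze$ are Zariski dense in $S$. Then $\UU$ has only the Hodge types $(-1,0)$ and $(0,-1)$.}
\ms
The proof takes place at one large prime $p$. A zero $s$ gives a Frobenius invariant flat section on its residue polydisc, lying in $F^0$ at $s$. If the zeros have bounded ramification, Frobenius shows that these sections sweep out an algebraic germ in the space of flat sections, and the Ax--Schanuel theorem applies. The difficulty is that the zeros may be arbitrarily ramified. We overcome it by showing that the locus where a flat section stays bounded is cut out by power series in characteristic $p$, see Proposition~(2.3).
\sk
The use of Frobenius in such problems goes back to Raynaud \cite{Ra} and Buium \cite{Bu}. See \cite{DS} for a recent version for unramified points of abelian varieties. Ax--Schanuel was applied to $p$-adic period maps in \cite{LV}, and it was played against Griffiths transversality in \cite{BKU}. The proof of Proposition~(2.3) is modeled on Demailly's proof of Siu's theorem on Lelong numbers \cite{Dem}, with the Frobenius roots of \cite{BMS} in place of multiplier ideals.
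\sk
Section 1 contains the arguments from Hodge theory. Section 2 treats the integrality of flat sections. In Section 3 we attach flat sections to the zeros, and in Section 4 we complete the proofs.
\bs\bs
\vbox{\centerline{\bf 1. Normal functions and monodromy}
\bs\nin
In this section we collect what is needed about the monodromy of $\nu$.}
\ms\nin
{\bf 1.1.~\'Etale normal functions.} For each prime $\ell$, the class of $\xi$ in continuous \'etale cohomology gives an extension of lisse sheaves on $S$
$$0\to\HH_\ell\to\EE_\ell\buildrel{\ep}\over\to\Z_\ell\to0,$$
compatible with pull-back. Over $\C$ it is obtained by tensoring with $\Z_\ell$ the admissible extension $\EE$ of $\Z$ by $\HH$ which corresponds to $\nu$, see \cite[\S9]{Ja}, \cite[\S2]{Ch}. We write $E$, $H$ for fibers of $\EE$, $\HH$. A vector $x$ is called {\it normalized} if $\ep(x)=1$.
\sk
Thus $s\in\Ze$ if and only if, for every $\ell$, the Galois group of $k(s)$ fixes a normalized vector $e_{s,\ell}\in\EE_{\ell,s}$. We then call $s$ a {\it zero}. By the Weil conjectures, no open subgroup of this Galois group fixes a nonzero vector of $\HH_{\ell,s}$. So $e_{s,\ell}$ is unique, and being a zero is unaffected by finitely generated extensions of $k(s)$.
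\ms\nin
{\bf 1.2.~Translations.} In the rest of this section $S$ is geometrically connected of dimension $n$. Let $G\subset{\rm GL}(E_\Q)$ be the Zariski closure of the monodromy of $S(\C)$. Its elements acting trivially on $H$ are the translations $x\mapsto x+\ep(x)u$, where $u$ runs over a subspace $U\subset H_\Q$. This defines a subvariation $\UU\subset\HH_\Q$, since $G^\circ$ is normal in the generic Mumford--Tate group \cite{An}. It does not change under a dominant generically finite base change. The group $G/U$ is reductive \cite{De}, so $U=0$ if and only if $G$ fixes a normalized vector.
\ms\nin
{\bf Lemma~1.3.} {\it If $U=0$ and some closed point $s$ is a zero, then $\Ze=S$.}
\ms\nin
{\it Proof.} The space $E_{\Q_\ell}$ is the direct sum of the $G$-invariants and of the other isotypic components. Both summands are stable under $\pi_1(S)$, and the second lies in $H_{\Q_\ell}$. By (1.1), $e_{s,\ell}$ lies in the first. So it is fixed by an open subgroup of $\pi_1(S)$. Its translates under $\pi_1(S)$ have the same property, and therefore coincide with it.
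\ms\nin
{\bf Proposition~1.4.} {\it If $\UU$ has only the types $(-1,0)$, $(0,-1)$ and the closed zeros are Zariski dense, then $U=0$.}
\ms\nin
{\it Proof.} Assume $U\ne0$. Polarize $\HH$ by means of the Lefschetz decomposition. Put $U_1=U$ if $G$ acts trivially on $U$. Otherwise let $U_1$ be the orthogonal complement of $U^G$ in $U$. The orthogonal projection $H_\Q\to U_1$ is $\pi_1(S)$-equivariant after tensoring with $\Q_\ell$, because $\pi_1(S)$ normalizes $G$ and respects the polarization. Let $H_1$ be the image of $H$, and $\EE_1$ the push-out of $\EE$. Its monodromy group contains the translations by $U_1$.
\sk
The admissible variation $\EE_1$ comes from a section $P$ of an abelian scheme $J$ over $S_\C$, see \cite{De}, \cite{Sa1}. Enlarge $k$ so that $J$ and $P$ are defined over it. Kummer theory of $P$ gives a second action of $\pi_1(S)$ on $E_1\otimes\Z_\ell$, which agrees with the first on the geometric fundamental group. For $\gamma\in\pi_1(S)$, the ratio of the two actions of $\gamma$ preserves $\ep$ and commutes with the monodromy, in particular with all the translations. Hence it is the translation by an element of $U_1^G$.
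\sk
If $U_1^G=0$, the two actions agree. At a closed zero $s$ the Kummer class of $P(s)$ then vanishes for all $\ell$, and $P(s)=0$ by the theorem of Mordell--Weil and Lang--N\'eron. If $U_1^G=U_1$, we may assume $J$ constant, and the two extension classes differ by a class coming from ${\rm Spec}\,k$. The same argument gives $P(s)=P(s')$ for any two $\bar k$-valued zeros. In both cases $P$ is constant by density. This contradicts $U_1\ne0$.
\ms\nin
{\bf Proposition~1.5.} {\it Trivialize $\EE$ near $s\in S(\C)$, and set
$$\Zc:=\{(z,x)\mid x\in F^0_zE_\C,\ \ep(x)=1\}.$$
Assume there is a morphism from a smooth formal germ $\widehat C$ to $\Zc$, centered above $s$, such that
\sk\nin
{\rm(a)} no nonzero element of the algebraic local ring $\Oc_{S_\C,s}$ vanishes on $\widehat C$,
\sk\nin
{\rm(b)} $\widehat C\to E_\C$ is a submersion onto the completion of an irreducible algebraic subvariety $L$ at a smooth point.
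\sk\nin
Then $\UU$ has only the types $(-1,0)$, $(0,-1)$.}
\ms\nin
{\it Proof.} Let $\Zc_L\subset\Zc$ be defined by $x\in L$. Call a connected locally closed submanifold of $\Zc_L$ {\it good} if it is submersive over $L$ and has Zariski dense image in $S_\C$. The germ $\widehat C$ maps into an irreducible component of the analytic germ $\Zc_L$. This component has a formal section over $L$ by (b), hence an analytic one by Artin approximation. Together with (a) this shows that good submanifolds exist.
\sk
Push out $\EE$ along the orthogonal projection $H_\Q\to U$, and replace $L$ by the closure of its image. The image of a suitable open part of a good submanifold is good. So we may assume $H_\Q=U$. Set
$$b:=\dim H_\C/F^0,\qquad b':=\dim F^{-1}/F^0.$$
We have to show $b\les b'$.
\sk
Take a good $V$ of maximal dimension. It is open in any component of $\Zc_L$ containing it, so we may shrink it to be open in $\Zc_L$. The fiber of $V$ over $x\in L$ is then open in $\{z\mid x\in F^0_z\}$. Near any of its points this set is defined by $b'$ equations, cf.~\cite[\S5.3]{Vo}. Indeed, split $F$ holomorphically and write $x=\sum x_j(z)$. Along an arc on which $x_{-1}=0$, Griffiths transversality gives a homogeneous linear differential equation for $\sum_{j\les-2}x_j$, and this sum vanishes at the initial point. Therefore
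$$\dim V\ges\dim L+n-b'.\leqno(1.5.1)$$
\sk
The period map takes values in the orbit $\check D=G^\circ(\C)F_s$. We use the Ax--Schanuel theorem of Chiu \cite{Chi} and Gao--Klingler \cite[Thm.~1.1]{GK} in the following form. If an irreducible analytic germ $Y\subset S(\C)$ is Zariski dense in $S_\C$ and is mapped into a closed algebraic subset $D'\subset\check D$, then
$$\dim Y\les n+\dim D'-\dim\check D.$$
As $G^\circ$ is transitive on the normalized vectors, the variety $\{(F,x)\in\check D\times L\mid x\in F^0\}$ has dimension $\dim\check D+\dim L-b$. Shrink $V$ so that it is submersive onto some $Y\subset S(\C)$, with fibers of dimension $\delta$. Then $Y$ is mapped into $\{F\mid\dim(L\cap F^0)\ges\delta\}$, whose closure has dimension at most $\dim\check D+\dim L-b-\delta$. Hence
$$\dim V=\dim Y+\delta\les\dim L+n-b.$$
Comparing with (1.5.1), we get $b\les b'$.
\ms\nin
{\bf Lemma~1.6.} {\it Let $N_1,\dots,N_r$ be the logarithms of the local monodromies of $\EE$, assumed unipotent, at a point of a normal crossing boundary. Set $N(a)=\sum a_jN_j$, and let $m\ges1$. There is a finite set of normalized vectors of $E_\R$ such that, if $a\in\Z_{>0}^r$ and $N(a)$ kills a normalized vector of $\frac1mE_\Z$, then $N(a)$ kills a member of this set.}
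\ms\nin
{\it Proof.} Let $(F,M)$ be Deligne's $\R$-splitting of the limit mixed Hodge structure. It generates an admissible nilpotent orbit. Let $x\in\frac1mE_\Z$ be normalized and killed by $N(a)$. Its $(0,0)$-component $x'$ is real, normalized and killed by $N(a)$. Since $\HH$ has weight $-1$, we have $x-x'\in H_\R\cap\ker N(a)\subset M_{-1}$. So $x'$ has its image in a fixed lattice of $E_\R/M_{-1}$, and belongs to a fixed discrete subgroup of the $(0,0)$-part.
\sk
For every $y>0$, the vector $x'$ is the unique real normalized vector in $\exp(\sqrt{-1}\,yN(a))F^0$. It thus gives the canonical real grading of the weight filtration at this point of the orbit. This grading is bounded on the standard vertical strip by \cite[Cor.~2.34]{BP}. So there are only finitely many $x'$.
\bs\bs
\vbox{\centerline{\bf 2. Integrality of flat sections}
\bs\nin
In this section we study power series solutions of a connection with Frobenius structure. It is independent of the other sections.}
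\ms\nin
{\bf 2.1.~Notation.} Let $p$ be an odd prime, and $\F$ the residue field of $\C_p$. Let $K$ be the tilt of $\C_p$, with its surjective multiplicative map $y\mapsto y^\sharp$ to $\C_p$. The valuations satisfy $v(p)=1$ and $v(y)=v(y^\sharp)$. The valuation of a vector or a set is the infimum over its members. Let $\Delta^n\subset\C_p^n$ be the open unit polydisc.
\sk
For a perfect ring $P$, an element of $W(P)[1/p]$ is uniquely a sum $\sum p^j[\eta_j]$. We call the $\eta_j$ with $j<0$ its {\it polar digits}. Let $B$ be the completion of $W(O_K)[1/p]$ for the multiplicative valuation
$$\omega\bigl(\textstyle\sum p^j[\eta_j]\bigr)=\min_j\,(j+v(\eta_j)).$$
Fontaine's ring $A_{\rm cris}$ lies in the unit ball of $B$. The Frobenius $\phi$ of $B$, the map $\theta:B\to\C_p$ with $\theta[y]=y^\sharp$, and the reduction $B\to W(\F)[1/p]$ do not decrease valuations.
\sk
Let $A$ be a perfect domain of characteristic $p$. Let $\Oc_n(A)$ be the ring of series $\sum a_\alpha z^\alpha$ in $z_1,\dots,z_n$ over $W(A)[1/p]$ such that $v_p(a_\alpha)+c|\alpha|\to\infty$ for all $c>0$. Extend $\phi$ to it by $z_j\mapsto z_j^p$. We fix a vector $x$ with entries in $\Oc_n(A)$ such that
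$$z_j\,\partial x/\partial z_j=G_j\,x,\qquad x=\Phi\,\phi(x),\leqno(2.1.1)$$
where the $G_j$ and $p^d\Phi$ are matrices over $W(A)[[z]]$, for some $d\ges0$.
\sk
A {\it point} $y$ consists of a homomorphism $\chi:A\to\F\subset O_K$ and of elements $y_1,\dots,y_n$ of the maximal ideal of $O_K$. Substituting $z_j=[y_j]$, we get a vector $x[y]$ over $B$ with $\theta(x[y])=x(y^\sharp)$. For rational $c>0$ choose $\varpi_c\in K$ of valuation $c$, and set $W_c:=W(O_K)/[\varpi_c]$. This ring has no $p$-torsion, and the $[y_j]$ are nilpotent in it. So $x[y]$ also makes sense, as a finite sum, over $W_c[1/p]$. Define
$$\lambda(y):=\sup\{c\mid x[y]\hbox{ has entries in }W_c\}\in[0,\infty].$$
\sk
Set $P:=A[z_1^{1/p^\infty},\dots,z_n^{1/p^\infty}]$. Let $x_N$ be the part of $x$ of degree $<N$, and $\bb_N\subset P$ the finite set of polar digits of the entries of $x_N([z_1],\dots,[z_n])$. An element of $W(O_K)[1/p]$ has its image in $W_c$ exactly when its polar digits have valuation $\ges c$. Hence
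$$\min\bigl(\lambda(y),Nv(y)\bigr)=\min\bigl(v(\bb_N(y)),Nv(y)\bigr).\leqno(2.1.2)$$
\ms\nin
{\bf Lemma~2.2.} {\it {\rm(i)} If $\omega(x[y])\ges0$, then $\lambda(y)\ges1$.
\sk\nin
{\rm(ii)} If $\lambda(y)>c>0$, then $\omega(x[y])$ has a lower bound depending only on $c,d,p$.
\sk\nin
{\rm(iii)} If $\lambda(y)>c>0$ and $y'_j=y_j(1+h_j)$ with $v(h_j)\ges c$, then $\lambda(y')\ges c$.}
\ms\nin
{\it Proof.} (i) For large $N$ we have $\omega(x_N[y])\ges0$, so the polar digits have valuation $\ges1$.
\sk
(ii) Write $x[y]=b+[\varpi_c]b'$ with $b$ over $W(O_K)$ and $b'$ over $B$. Let $\Psi=\Phi[y]\circ\phi$ and $\delta=\Psi b-b$. The vector $p^d\delta$ is integral and vanishes in $W_c[1/p]$, so it is divisible by $[\varpi_c]$. Since $\Psi$ fixes $x[y]$, we have
$$x[y]-b=\delta+\Psi\delta+\cdots+\Psi^{l-1}\delta+\Psi^l([\varpi_c]b').$$
The last term has valuation $\ges cp^l-dl+\omega(b')$, which tends to infinity. Moreover $\omega(\Psi^j\delta)\ges cp^j-d(j+1)$. This gives the bound.
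\sk
(iii) In $W_c$ we have $[1+h_j]=1+pu_j$ for some $u_j$. Taylor's formula gives the finite sum
$$x[y']=\sum_\alpha\frac{(pu)^\alpha}{\alpha!}\,(z^\alpha\partial^\alpha x)[y].$$
By (2.1.1), $z^\alpha\partial^\alpha x$ is the product of an integral matrix with $x$. So each term is integral.
\ms\nin
{\bf Proposition~2.3.} {\it There is a subset $\Gc\subset A[[z]]$ such that, for every point $y$,}
$$\frac{v(\Gc(y))}{n+2}\les\lambda(y)\les v(\Gc(y))+v(y_1\cdots y_n).$$
\nin
{\it Proof.} For a finite set $\bb\subset P$ and $t>0$, let $\la\bb\ra^t$ be the ideal generated by the products $\prod_{b\in\bb}b^{e_b}$ with $0\les e_b\in\Z[1/p]$ and $\sum e_b\ges t$. Since $p$-th roots are additive, $\bb'\subset\la\bb\ra^1$ implies $\la\bb'\ra^t\subset\la\bb\ra^t$.
\sk
Let $N=p^l$. Modulo $W(P)$, each entry of $x_N[z]$ is a finite sum of terms $p^{-j}[\eta]$, where $\eta$ either belongs to $\bb_{pN}$ or is a multiple of a monomial $z^\alpha$ with $|\alpha|\ges N$. The digits of such a sum are polynomials in $p$-power roots of the $\eta$, homogeneous of degree one. So $\bb_N\subset\la\bb_{pN},z_1^N,\dots,z_n^N\ra^1$, and for $t>1$ we get
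$$\la\bb_{p^l}\ra^t\subset\la\bb_{p^{l+1}}\ra^{t-2^{-l}}+\la z_1,\dots,z_n\ra^{(p/2)^l}.\leqno(2.3.1)$$
\sk
Take $l_0\ges1$ and $\eta\in\bb_{p^{l_0}}$. Start from $\eta_{l_0}=\eta^{n+2}$ and apply (2.3.1) repeatedly. As $\sum_{l\ges1}2^{-l}=1$, we obtain for $l\ges l_0$ elements
$$\eta_l\in\la\bb_{p^l}\ra^{n+1}\quad\hbox{with}\quad\eta_{l+1}-\eta_l\in\la z_1,\dots,z_n\ra^{(p/2)^l}.$$
Write $\eta_l=\sum_\beta g_{l,\beta}\,z^\beta$ with $g_{l,\beta}\in A[z]$ and $\beta\in([0,1)\cap\Z[1/p])^n$. The difference $g_{l+1,\beta}-g_{l,\beta}$ has order $\ges(p/2)^l-n$, so $g_{l,\beta}$ converges to some $g_\beta\in A[[z]]$. Let $\Gc$ consist of these $g_\beta$, for all $l_0$, $\eta$ and $\beta$.
\sk
Assume $\lambda(y)<\infty$. For large $l_0$, (2.1.2) gives $\eta\in\bb_{p^{l_0}}$ with $v(\eta(y))=\lambda(y)$. Then $v(g_{l_0,\beta}(y))\les(n+2)\lambda(y)$ for some $\beta$. The same holds for $g_\beta$ if $l_0$ is large enough. This proves the first inequality.
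\sk
Now let $0<c<\lambda(y)$, and take $l$ large. By Lemma~(2.2)(iii) and (2.1.2), the finite sum
$$\eta_l\bigl(y_1(1+h_1),\dots,y_n(1+h_n)\bigr)=\textstyle\sum_\alpha\gamma_\alpha h^\alpha$$
has valuation $\ges(n+1)c$ whenever $v(h)\ges c$. By the maximum principle $v(\gamma_\alpha)\ges(n+1-|\alpha|)c$, which is $\ges c$ for $\alpha\in[0,1)^n$. Modulo $(h_1,\dots,h_n)$ the same sum equals
$$\textstyle\sum_\beta g_{l,\beta}(y)\,y^\beta\,(1+h)^\beta.$$
The $(1+h)^\beta$ and the $h^\alpha$, with exponents in $[0,1)^n$, are two $\F_p$-bases of $\F_p[h^{1/p^\infty}]/(h_1,\dots,h_n)$. Hence $v(g_{l,\beta}(y)y^\beta)\ges c$ for all $\beta$. Letting $l\to\infty$, we get the second inequality.
\ms\nin
{\bf 2.4.~Generic specializations.} Let $T$ be a set with an ultrafilter. The words {\it almost all} refer to this ultrafilter. Let $\chi_s:A\to\F$ ($s\in T$) be homomorphisms such that
$$\hbox{each nonzero $\delta\in A$ has $\chi_s(\delta)\ne0$ for almost all $s$.}\leqno(2.4.1)$$
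Taking unions over the nonzero $\delta\in A$, set
$$\textstyle\Rc_n:=\bigcup_\delta W(A[1/\delta])[[z]],\qquad\Oc_n:=\bigcup_\delta\Oc_n(A[1/\delta]).$$
For almost all $s$, an element $f\in\Oc_n$ specializes to an analytic function $f_s$ on $\Delta^n$. Each coefficient of $f$ keeps its valuation for almost all $s$. A finite Boolean combination $\Sigma$ of equations taken from $\Rc_n$ is called {\it constructible}, and defines subsets $\Sigma_s\subset\Delta^n$. We say that $f$ is {\it bounded on} $\Sigma$ if one constant bounds $|f_s|$ on $\Sigma_s$ for almost all $s$.
\ms\nin
{\bf Lemma~2.5.} {\it For any family of points $\zeta_s\in\Delta^n$ there is an integer $\mu$ with the following property. Let $\Sigma$ be constructible, and $f$ a vector over $\Oc_n$ which is bounded on $\Sigma$. If $\Sigma_s\cap\{f_s=0\}$ contains $\zeta_s$ for almost all $s$, then for almost all $s$ it contains a point of degree $\les\mu$ over $W(\F)[1/p]$.}
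\ms\nin
{\it Proof.} We use induction on $n$. Assume first that no nonzero element of $\Rc_n$ vanishes at almost all $\zeta_s$, as is the case for $n=0$. Let $h$ be the product of the nonzero series used to define $\Sigma$. Then $\Sigma\supset\{h\ne0\}$, so $hf$ is bounded on the whole polydisc. Its coefficients are therefore bounded, and its entries lie in $\Rc_n[1/p]$. They vanish at almost all $\zeta_s$, so $hf=0$. Any $W(\F)$-point of $\Delta^n$ with $h_s\ne0$ will do, and we take $\mu=1$.
\sk
Otherwise fix a nonzero $Q\in\Rc_n$ vanishing at almost all $\zeta_s$. Divide it by a power of $p$, make a substitution $z_j\mapsto z_j+z_n^{e_j}$ ($j<n$), and invert one more element of $A$. By Weierstrass preparation we may then assume that $Q$ is a monic polynomial of degree $e$ in $z_n$, congruent to $z_n^e$ modulo $(p,z_1,\dots,z_{n-1})$. Let $\mu'$ be the integer attached to the projections $\zeta'_s\in\Delta^{n-1}$, and put $\mu=e\mu'$.
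\sk
Given $\Sigma$ and $f$, add the equation $Q=0$ to $\Sigma$. By division we may assume that all the series involved are polynomials in $z_n$. Division converges in $\Oc_n$ as well, because the remainder of $z_n^j$ has coefficients in $(p,z_1,\dots,z_{n-1})^{\lfloor j/e\rfloor}$. Euclid's algorithm now gives a constructible $\Sigma'$ containing almost all $\zeta'_s$, and a polynomial $Q_1\in\Rc_{n-1}[z_n]$ with leading coefficient nowhere zero on $\Sigma'$, whose roots are the fibers of $\Sigma$ over $\Sigma'$. Let $f'$ be the vector of coefficients of the resultant
$${\rm Res}_{z_n}\bigl(Q_1,\textstyle\sum_jX_jf_j\bigr)\in\Oc_{n-1}[X_1,X_2,\dots].$$
By the product formula for the resultant, $f'$ is bounded on $\Sigma'$, and it vanishes there exactly on the image of $\Sigma\cap\{f=0\}$. The induction hypothesis for $\Sigma'$ and $f'$ gives the assertion.
\ms\nin
{\bf Proposition~2.6.} {\it Let $f$ be the product of a matrix over $W(A)[[z]]$ with $x$. Let $y_s$ be points above the $\chi_s$ such that $\omega(x[y_s])\ges0$ and $f_s(y_s^\sharp)=0$ for almost all $s$. Then there is a rational $\rho>0$ with the following property. If $h\in W(A)[[z]]$ and $h_s(y_s^\sharp)\ne0$ for almost all $s$, then for almost all $s$ there is $z\in\Delta^n$ with}
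$$v(z)\ges\rho,\qquad f_s(z)=0,\qquad h_s(z)\ne0.$$
\nin
{\it Proof.} Let $I$ be the set of $j$ for which the limit of $v(y_{s,j})$ along the ultrafilter is nonzero. Take $c\in(0,1)$ smaller than these limits. For a point $y$, let $y_I=(y_j)_{j\in I}$, and let $y'$ be obtained by replacing these coordinates by $0$. The definition of $\lambda$ gives
$$\min(\lambda(y),v(y_I))=\min(\lambda(y'),v(y_I)).$$
Let ${\mathfrak a}\subset A[[z]]$ be generated by the $z_j$ ($j\in I$) and by the set $\Gc$ which Proposition~(2.3) attaches to $x|_{z_I=0}$. By that proposition and Lemma~(2.2)(i),
$$v({\mathfrak a}(y_s))\ges c/2\ \hbox{ for almost all $s$},\qquad\lambda(y)\ges\frac{v({\mathfrak a}(y))}{n+2}\ \hbox{ for all $y$}.\leqno(2.6.1)$$
\sk
Order the monomials by degree and then lexicographically. Choose $g_1,\dots,g_l\in{\mathfrak a}$ whose lowest monomials generate the ideal of lowest monomials of ${\mathfrak a}$, and let $\delta$ be the product of their coefficients. The division algorithm shows that the $g_j$ generate ${\mathfrak a}\,A[1/\delta][[z]]$. So $v({\mathfrak a}(y))=\min_jv(g_j(y))$ if $\chi(\delta)\ne0$.
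\sk
Lift the $g_j$ to $\tilde g_j\in W(A)[[z]]$. The valuations of $\tilde g_j(y^\sharp)$ and $g_j(y)$ are equal, or are both $\ges1$. Take an integer $M>2/c$, and define $\Sigma$ in the variables $z,u_1,\dots,u_l$ by
$$\tilde g_j(z)^M=p\,u_j\quad(1\les j\les l).$$
By (2.6.1), almost all $y_s^\sharp$ lift to points $\zeta_s\in\Sigma_s\subset\Delta^{n+l}$. Any point $(y^\sharp,u)$ of $\Sigma_s$ has $v(g_j(y))\ges1/M$, and hence $\lambda(y)\ges1/(M(n+2))$. So $x$ and $f$ are bounded on $\Sigma$ by Lemma~(2.2)(ii). Apply Lemma~(2.5) to $\Sigma\cap\{h\ne0\}$. The integer $\mu$ does not depend on $h$, and $\rho=1/\mu$ has the required property.
\bs\bs
\vbox{\centerline{\bf 3. Flat sections attached to zeros}
\bs\nin
In this section we work under the assumptions of Proposition~1, and produce a Zariski dense set of $p$-adic zeros in polydiscs of a fixed radius.}
\ms\nin
{\bf 3.1.~Crystalline comparison.} To prove Proposition~1 we may enlarge $k$, make a dominant generically finite base change, replace $\xi$ by a multiple, and pull it back to $X\times{\mathbf P}^1$. By \cite[\S5]{Kl} and Bertini's theorem, we may thus assume that $\xi$ is the difference of two subvarieties with geometrically irreducible generic fibers (a degeneracy locus of a very ample bundle, and a complete intersection). After shrinking $S$, we then have $\EE_\Q=R^{2i-1}\pi'_*\Q(i)$, where $\pi':X\setminus|\xi|\to S$. By \cite{ALT} we may assume that $S=\overline S\setminus D$, with $\overline S$ smooth projective and $D$ a simple normal crossing divisor, and that $\pi'$ has a semistable compactification over $(\overline S,D)$.
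\sk
Choose a large prime $p$, an embedding $k\subset\Q_p$, and an isomorphism $\Qp\cong\C$ over $k$. We may assume that the semistable family extends over $\Z_p$. Its logarithmic de Rham cohomology gives an extension of vector bundles
$$0\to\Hc\to\Ec\buildrel{\ep}\over\to\Oc\to0$$
on the model of $\overline S$. It has a filtration $F$ by subbundles and a connection with nilpotent residues $\Nc_j$. For large $p$ we also have the following.
\ms\nin
(A) At a $W(\F)$-point of an open stratum of $D$, the fiber of $(\Ec,\Nc_j,\ep)$ is isomorphic to $(E\otimes W(\F),N_j,\ep)$.
\ms
Indeed, this holds at complex points, where the factor $-2\pi\sqrt{-1}$ is removed by using a grading of the limit mixed Hodge structure. The scheme of such isomorphisms is then a torsor over the stratum in characteristic zero. So it is smooth and surjective for large $p$.
\sk
By a {\it chart} we mean an \'etale algebra $R$ over $\Z_p[t_1,\dots,t_r,t_{r+1}^{\pm1},\dots,t_n^{\pm1}]$ with a birational morphism from ${\rm Spec}\,R$ to the model of $\overline S$. We require that $D$ pulls back to a divisor with support $t_1\cdots t_r=0$, that the morphism is an open immersion outside it, and that ${\rm Gr}_F\Ec$ is free. Let $D_0$ be the stratum $t_1=\dots=t_r=0$.
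\sk
Let $s\in S(\Qp)$ be an integral point of a chart, defined over a finite extension $k_s$ of $\Q_p$ with residue field $\F_q$. Assume that its reduction $\bar s$ lies in $D_0$. The $z_j=t_j-[t_j(\bar s)]$ are coordinates on the residue polydisc. Choose $y_j\in O_K$ with $y_j^\sharp=z_j(s)$, and let $\Ec[y]$ be the pull-back of $\Ec$ to $A_{\rm cris}$ by $z_j\mapsto[y_j]$. We use the relative logarithmic comparison theorem of Faltings \cite[Thms.~2.6$'$, 6.2 and 6.3]{Fa}, which says that $\Ec$ and $\EE_p$ are associated. It gives the next two statements.
\ms\nin
(B) $\Ec$ is a logarithmic crystal, with a Frobenius isomorphism $\Phi$ on $\Ec[1/p]$ compatible with $\ep$.
\ms\nin
(C) There is an isomorphism $\EE_{p,s}\otimes B_{\rm cris}\cong\Ec[y]\otimes B_{\rm cris}$ compatible with $\ep$, Frobenius, filtrations and the Galois group of $k_s$. It maps $\EE_{p,s}$ into $\tau^{-d}\Ec[y]$, where $\tau\in A_{\rm cris}$ is Fontaine's period of $\Z_p(1)$ and $d$ is independent of $s$.
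\ms
The Galois action on the right uses parallel transport. The integer $d$ is uniform because (C) is the specialization at $s$ of a single isomorphism over the period ring of the chart.
\ms\nin
{\bf 3.2.~The class of a zero.} Let $s$ be as above, and set $a_j={\rm ord}_{k_s}t_j(s)>0$ for $j\les r$. Let $\Ec_0$ be the fiber of $\Ec[1/p]$ at $z=0$. It is a vector space over $W(\F_q)[1/p]$ with a semilinear Frobenius $\Phi_0$, and it contains the fiber $\Hc_0$. Let $\Phi_q$ be the linear map $\Phi_0^{\log_pq}$. Then
$$\hbox{the eigenvalues of $\Phi_q$ on $\Hc_0\cap\ker\Nc(a)$ have complex absolute value $<1$.}\leqno(3.2.1)$$
Indeed, $\Hc$ is pure of weight $-1$ outside $D$ by \cite{KM}. If $r>0$, restrict it to the curve through $\bar s$ on which $t_j=u^{a_j}$ for $j\les r$ and the other $t_j$ are constant. For a pure overconvergent $F$-isocrystal on a curve, the local monodromy filtration is the filtration by weights \cite[Thm.~10.8]{Cr}. So the weights on the kernel of the residue are $\les-1$.
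\sk
There is a unique formal isomorphism $\Theta:\Ec_0[[z]]\to\Ec$ with $\Theta(0)=1$ which transforms $d+\sum_{j\les r}\Nc_j\,dz_j/z_j$ into the connection of $\Ec$. For the Frobenius lift $z_j\mapsto z_j^p$ it satisfies $\Theta\Phi_0=\Phi\,\phi(\Theta)$. Hence its coefficient of $z^\alpha$ has valuation $\ges-O(1+\log|\alpha|)$, uniformly in $s$ (Dwork's argument). Evaluating the multivalued flat sections at $[y]$, we get Galois invariant vectors
$$\Theta[y]\,\exp\bigl(-\textstyle\sum_{j\les r}\Nc_j\log[y_j]\bigr)x_0\in\Ec[y]\otimes B_{\rm st}\qquad(x_0\in\Ec_0).\leqno(3.2.2)$$
By dimension these are all the invariants. Frobenius acts on them by $\Phi_0$. Such a vector has entries in $B_{\rm cris}$ if and only if $\Nc(a)x_0=0$.
\sk
Assume that $s$ is a zero. By (C), $e_{s,p}$ is of the form (3.2.2), with
$$\ep(x_0)=1,\qquad\Phi_0x_0=x_0,\qquad\Nc(a)x_0=0.$$
These conditions determine $x_0$, by (3.2.1). By the last one we may replace each $y_j$ under the logarithm by a unit $y_j/\varpi^{a_j}$, for a suitable $\varpi\in K$. The logarithms then lie in $B$ and have zero reduction. So $e_{s,p}$ has entries in $B$, and its reduction is $x_0$. Fix an integer $c_0\ges d\,\omega(\tau)$. In a basis of $\Ec$, (C) gives
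$$\omega(e_{s,p})\ges-c_0,\qquad v(x_0)\ges-c_0,\qquad\theta(e_{s,p})\in F^0\Ec_s.\leqno(3.2.3)$$
\ms\nin
{\bf 3.3.~Removing the logarithms.} Let $T\subset S(\bar k)\subset S(\Qp)$ be the set of zeros. Since it is dense, it has an ultrafilter containing its intersection with every nonempty Zariski open subset of $S_{\Q_p}$. Finitely many strata $D_0$ of charts cover the special fiber. So almost all $s$ reduce into one connected component of the stratum $D_0$ of one chart.
\sk
Let $m_a$ generate the ideal $\ep(E\cap\ker N(a))\subset\Z$. For $\ell\ne p$ the sheaf $\EE_\ell$ is lisse on the model of $S$ and tame along $D$. By Abhyankar's lemma, the image of the inertia group of $k_s$ on $\EE_{\ell,s}\cong E\otimes\Z_\ell$ is topologically generated by $\exp N(a)$. Since it fixes $e_{s,\ell}$, the prime $\ell$ does not divide $m_a$. By (A) and (3.2.3), $v_p(m_a)\les c_0$. Thus Lemma~(1.6) applies with $m=p^{c_0}$, and a single normalized vector $w$ is killed by $N(a)$ for almost all $s$.
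\sk
The vectors $b\in\Q_{\ges0}^r$ with $N(b)w=0$ form a rational polyhedral cone. Subdivide it into unimodular cones. One of these contains $a$ in its relative interior for almost all $s$. Pull back the chart to the corresponding affine toric variety over ${\mathbf A}^r$. We get a new chart, in which almost all $s$ are integral and reduce into the new $D_0$. {\it From now on the notation of $(3.1)$ and $(3.2)$ refers to this chart.}
\sk
The new residues are operators $\Nc(b)$ with $N(b)w=0$. Hence $\ep$ is surjective on the $F$-isocrystal
$$\Ec':=\textstyle\bigcap_{j\les r}\ker\Nc_j\subset\Ec[1/p]|_{D_0}.$$
By (3.2.1), $\Phi_0-1$ is bijective on $\Ec'_0\cap\Hc_0$. So $\Ec'_0$ contains a normalized vector fixed by $\Phi_0$, and this vector must be $x_0$. Consequently $x_s:=\Theta x_0$ is a Frobenius invariant flat section, analytic on the whole residue polydisc. It depends only on $\bar s$, and (3.2.3) becomes
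$$\omega(x_s[y])\ges-c_0,\qquad v(x_s(0))\ges-c_0,\qquad x_s(s)\in F^0.\leqno(3.3.1)$$
\ms\nin
{\bf Proposition~3.4.} {\it There are a perfect domain $A$ with a map $R\to A$, homomorphisms $\chi_s:A\to\F$ above the $\bar s$ satisfying $(2.4.1)$, and a Frobenius invariant flat section $x$ of $\Ec$ over $\Oc_n(A)$ which specializes to $x_s$ for almost all $s$.}
\ms
Here $R$ is mapped to $W(A)[[z]]$ by $t_j\mapsto[t_j]+z_j$.
\ms\nin
{\it Proof.} The functions vanishing at almost all $\bar s$ form a prime ideal of $R/p$. Let $Y$ be a dense smooth affine open part of the subvariety which it defines, on which $\Ec'$ has constant Newton polygon. Let $A$ be the perfection of the ring of the universal pro-\'etale covering of $Y$. It is a domain integral over $\Oc(Y)$, so (2.4.1) holds for any choice of $\chi_s$ above $\bar s$.
\sk
On $Y$ the $F$-isocrystal $\Ec'$ has a slope filtration, and its part of slope $0$ corresponds to a representation of $\pi_1(Y)$, see \cite[\S\S3--4]{Ke}. Over $W(A)[1/p]$ the map $\Phi-1$ is bijective on the other graded pieces. Hence
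$$\V:=(\Ec'\otimes W(A))^{\Phi=1}$$
is a finite dimensional continuous $\Q_p$-representation of $\pi_1(Y)$, and each $\chi_s$ maps it isomorphically onto $(\Ec'_0\otimes W(\F))^{\Phi=1}$. Let $w_s\in\V$ correspond to $x_s(0)$. Write a basis of $\V$ in a basis of $\Ec$. A nonzero maximal minor keeps its valuation under almost all $\chi_s$. So almost all $w_s$ lie in a compact set, by (3.3.1).
\sk
Let $\Gamma\subset{\rm GL}(\V)$ be the image of $\pi_1(Y)$. Let $\Gamma'$ be the identity component of its Zariski closure, with Lie algebra $\g$. Let $O$ be a closed $\Gamma'$-orbit of normalized vectors over $\Qp\cong\C$. Some power $\gamma_s$ of the geometric Frobenius at $\chi_s$ lies in $\Gamma'$. It fixes $w_s$, and by (3.2.1) it contracts all normalized vectors to $w_s$ in the complex topology. Hence $O$ contains every $w_s$, and in particular it is defined over $\Q_p$.
\sk
Moreover $\gamma_s-1$ is invertible on the tangent space $\g w_s\subset\ker\ep$ of $O$, and
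$$(\gamma_s-1)\g w_s=\bigl(({\rm Ad}\,\gamma_s-1)\g\bigr)w_s\subset[\g,\g]w_s.$$
So $[\g,\g]$ spans the tangent space of $O$ at $w_s$, and by homogeneity at every point. Since $[\g,\g]\subset{\rm Lie}\,\Gamma$ by \cite[Cor.~7.9]{Bo}, the $\Gamma$-orbits in $O(\Q_p)$ are open. By compactness, almost all $w_s$ lie in one orbit. Changing the $\chi_s$ by elements of $\pi_1(Y)$, we may assume that they are all equal to one vector $w'\in\V$. Then we take $x=\Theta w'$, where $\Theta$ is formed over $W(A)$ as in (3.2).
\ms\nin
{\bf Corollary~3.5.} {\it There is a rational $\rho\in(0,1]$ such that the following set $T'$ is Zariski dense in $S_{\Q_p}$. It consists of the points $z\in S(\Qp)$ which lie in the polydisc $v(z)\ges\rho$ around some $\bar s$ as in $(3.3)$ and satisfy $x_s(z)\in F^0$.}
\ms\nin
{\it Proof.} By (B) and (3.3.1), Proposition~(2.6) applies to $p^{c_0}x$, with $f$ its image in $\Ec/F^0$. A nonzero $h\in R$ is nonzero at almost all $s$. So for almost all $s$ it is nonzero at some $\C_p$-point of the affinoid $\{v(z)\ges\rho,\ x_s(z)\in F^0\}$. This affinoid is defined over a finite extension of $\Q_p$, and therefore has a $\Qp$-point with $h\ne0$. Taking $h$ divisible by $t_1\cdots t_r$, we get a point of $T'$.
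\bs\bs
\vbox{\centerline{\bf 4. Proof of the main theorems}
\bs\nin
In this section we apply Frobenius to the set $T'$, and deduce the assertions of the introduction.}
\ms\nin
{\bf 4.1.~Proof of Proposition~1.} Let $\Tc$ be the affinoid of integral points of the chart with $v(t_j)\ges\rho$ for $j\les r$. The coordinates identify it with the product of the rigid generic fiber of $D_0$ and a closed polydisc. It is mapped to itself by the Frobenius lift $\phi:t_j\mapsto t_j^p$. Carry out the construction of $\Theta$ in the variables $t_1,\dots,t_r$, with $D_0$ as parameter space. It embeds the pull-back of $\Ec'$ as a subbundle $\Mc\subset\Ec|_\Tc$, stable under the connection and Frobenius. The $x_s$ are local sections of $\Mc$. The connection on $\Mc$ has no poles. Since $\Ec'$ is a convergent isocrystal, parallel transport in $\Mc$ is analytic on the affinoid of pairs of points congruent modulo $p^\rho$.
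\sk
The vectors $x_s(z)$ with $z\in T'$ are bounded, by (3.3.1) and the estimate for $\Theta$. Let $\Xc$ be the affinoid over $\Q_p$ of pairs $(z,x)$, where $z\in\Tc$ and $x\in\Mc_z\cap F^0$ is a normalized vector satisfying this bound. Let $\Xc_m\subset\Xc^{m+1}$ be the affinoid of sequences $(z^{(j)},x^{(j)})_{0\les j\les m}$ such that
$$z^{(j+1)}\equiv\phi(z^{(j)})\bmod p^\rho,\qquad x^{(j)}=\Phi\bigl(\hbox{transport of $x^{(j+1)}$ to $\phi(z^{(j)})$}\bigr).$$
Fix $\sigma\in{\rm Gal}(\Qp/\Q_p)$ inducing the $p$-th power on $\F$. A point $z\in T'$ is congruent to a Teichm\"uller point modulo $p^\rho$, so $\sigma z\equiv\phi(z)$. As $x_s$ is Frobenius invariant, we get points
$$P_m(z):=\bigl(\sigma^jz,\sigma^j(x_s(z))\bigr)_{0\les j\les m}\in\Xc_m(\Qp).$$
\sk
By Corollary~(3.5), $T'$ has an ultrafilter containing its intersections with the nonempty Zariski open subsets of $S_{\Q_p}$. The functions on $\Xc_m$ which vanish at almost all $P_m(z)$ form a prime ideal. Let $C_m\subset\Xc_m$ be the reduced and irreducible subspace which it defines. Forgetting the last term maps $C_{m+1}$ into $C_m$. So does forgetting the first term, because $C_m$ is defined over $\Q_p$ and hence contains almost all $\sigma P_m(z)$.
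\sk
The flat sections of $\Mc$ near $z$ form the space $\Ec'_0\otimes\Qp$. Map the formal germ of $C_m$ at $P_m(z)$ to this space by taking the flat section through $x^{(0)}$. The differential of this map is the covariant derivative of $x^{(0)}$, which is analytic on the whole smooth locus of $C_m$. Let $r_m$ be its generic rank. For almost all $z$, the point $P_m(z)$ is smooth and the rank there is $r_m$. The germ is then submersive onto a smooth formal germ $\Lambda_m\subset\Ec'_0\otimes\Qp$ of dimension $r_m$, centered at $x_s(0)$. With $\varphi:=\Phi_0\otimes\sigma$, the two forgetful maps give
$$\Lambda_{m+1}\subset\Lambda_m\cap\varphi(\Lambda_m).$$
So the sequence $r_m$ is non-increasing. Choose $m$ with $r_m=r_{m+1}$, and a point $z$ at which the above holds for $m$ and $m+1$. Then $\Lambda_m=\varphi(\Lambda_m)$.
\sk
The germ $\Lambda_m$ is defined over a finite extension of $\Q_p$. It is therefore stable under a positive power of the linear map $\Phi_q$. Take $x_s(0)$ as origin in the affine space of normalized vectors. The ideal of $\Lambda_m$ is stable under the semisimple part of this power, so it contains the eigencomponents of its elements. By (3.2.1), in eigencoordinates each eigenvalue belongs to only finitely many monomials. Hence the ideal is generated by polynomials, and $\Lambda_m$ is the completion of an algebraic variety at a smooth point.
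\sk
Let $\widehat C$ be the formal germ of $C_m$ at $P_m(z)$. A nonzero element of $R\otimes\Qp$ divides a nonzero element of $R$. The latter is nonzero on the irreducible space $C_m$, and hence on $\widehat C$. Evaluate flat sections at $z$ and use $\Qp\cong\C$. Then $\widehat C$ satisfies both conditions of Proposition~(1.5), and Proposition~1 follows.
\ms\nin
{\bf 4.2.~Proof of Theorem~1.} Spread out $X$, $S$ and $\xi$ over a $\Q$-variety with function field $k$. The points of $S$ are points of the spread with the same residue fields, so we may assume $k=\Q$.
\sk
Let $Y$ be an irreducible component of the closure of the set of closed zeros. Let $Y'\to Y$ be a resolution, viewed over its field of constants. Propositions~1 and (1.4) give $U=0$ on $Y'$. By Lemma~(1.3) every point of $Y'$ is a zero, so $Y\subset\Ze$.
\sk
Conversely, let $\eta$ be any zero, and $Y'$ a resolution of its closure. The Galois group of $k(\eta)$ surjects onto $\pi_1(Y')$, so every $\EE_\ell$ splits on $Y'$. Thus all closed points in the closure of $\eta$ are zeros. Therefore $\Ze$ is the closure of the set of closed zeros, and Theorem~1 is proved.
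\ms\nin
{\bf 4.3.~Proof of Corollary~1.} Set $Z'=\Ze\otimes_k\C$. Let $Y$ be an irreducible component of $Z$ or of $Z'$, and $Y'$ a resolution. By (1.1) we may enlarge $k$ so that $Y'$, and any given point on it, are defined over $k$. On $Y'$ the local system $\EE$ splits over $\Z$, since it does so over every $\Z_\ell$. This means that $\nu$ is constant there. By the theorem of the fixed part, $\EE_\Q$ is the direct sum of the constant variation $E_\Q^G$ and a subvariation of $\HH_\Q$.
\sk
If $Y$ meets $Z$, the normalized integral Hodge class at a common point lies in $E_\Q^G$, and so $Y\subset Z$. If $Y$ meets $Z'$, then $Y\subset Z'$ by Lemma~(1.3). This proves the assertion on connected components. Finally assume $H_\Q^G=0$. Then the normalized invariant integral vector is unique. It is a Hodge class everywhere and is fixed by $\pi_1(Y')$, so $Y\subset Z\cap Z'$.
\ms\nin
{\bf Remarks~4.4.} (i) Theorem~1 applied to $N\xi$ shows that the locus where ${\rm aj}(\xi_s)$ is killed by $N$ is closed. One cannot replace $\widehat\Z$ by a single $\Z_\ell$ or $\Q_\ell$. For a non-torsion section of a non-isotrivial elliptic surface, the $\ell$-adic invariant vanishes at the infinitely many parameters where the section is torsion of order prime to $\ell$.
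\ms
(ii) Our argument does not decide whether an isolated point of one of the two zero loci belongs to the other. In particular it says nothing on the field of definition of isolated points of $Z$. Recent announcements on fields of definition of Hodge loci are mentioned in \cite[\S4]{JS}, and they are not used here. The absoluteness of Hodge classes in mixed Hodge structures would give $Z\subset\Ze\otimes_k\C$, whereas Theorem~1 bounds $\Ze$ from above.

\begin{thebibliography}{KNU}
\bibitem[ALT]{ALT} K.~Adiprasito, G.~Liu and M.~Temkin, Semistable reduction in characteristic 0, arXiv:1810.03131.
\bibitem[An]{An} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compos.\ Math.\ 82 (1992).
\bibitem[BKU]{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, On the distribution of the Hodge locus, Invent.\ Math.\ 235 (2024).
\bibitem[BMS]{BMS} M.~Blickle, M.~Musta\c t\u a and K.~Smith, Discreteness and rationality of $F$-thresholds, Michigan Math.\ J.\ 57 (2008).
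\bibitem[Bo]{Bo} A.~Borel, Linear algebraic groups, 2nd ed., Springer, 1991.
\bibitem[BP]{BP} P.~Brosnan and G.~Pearlstein, On the algebraicity of the zero locus of an admissible normal function, Compos.\ Math.\ 149 (2013).
\bibitem[Bu]{Bu} A.~Buium, Geometry of $p$-jets, Duke Math.\ J.\ 82 (1996).
\bibitem[CT]{CT} A.~Cadoret and A.~Tamagawa, A uniform open image theorem for $\ell$-adic representations II, Duke Math.\ J.\ 162 (2013).
\bibitem[Ch]{Ch} F.~Charles, On the zero locus of normal functions and the \'etale Abel--Jacobi map, Int.\ Math.\ Res.\ Not.\ (2010), arXiv:0902.1948.
\bibitem[Chi]{Chi} K.~C.~T.~Chiu, Ax--Schanuel for variations of mixed Hodge structures, preprint, 2021.
\bibitem[Cr]{Cr} R.~Crew, Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup.\ 31 (1998).
\bibitem[De]{De} P.~Deligne, Th\'eorie de Hodge II, III, Publ.\ Math.\ IHES 40 (1971), 44 (1974).
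\bibitem[Dem]{Dem} J.-P.~Demailly, Regularization of closed positive currents and intersection theory, J.\ Algebraic Geom.\ 1 (1992).
\bibitem[DS]{DS} N.~Dogra and A.~Saha, Arithmetic jet spaces and the unramified Zilber--Pink conjecture for subvarieties of abelian varieties, arXiv:2610.17325.
\bibitem[Fa]{Fa} G.~Faltings, Crystalline cohomology and $p$-adic Galois-representations, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ.\ Press, 1989.
\bibitem[GK]{GK} Z.~Gao and B.~Klingler, The Ax--Schanuel conjecture for variations of mixed Hodge structures, Math.\ Ann.\ 388 (2024), arXiv:2101.10938.
\bibitem[Ja]{Ja} U.~Jannsen, Mixed motives and algebraic $K$-theory, Lect.\ Notes in Math.\ 1400, Springer, 1990.
\bibitem[JS]{JS} Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem[KNU]{KNU} K.~Kato, C.~Nakayama and S.~Usui, Analyticity of the closures of some Hodge theoretic subspaces, Proc.\ Japan Acad.\ Ser.\ A 87 (2011).
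\bibitem[KM]{KM} N.~Katz and W.~Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, Invent.\ Math.\ 23 (1974).
\bibitem[Ke]{Ke} K.~Kedlaya, Notes on isocrystals, J.\ Number Theory 237 (2022), arXiv:1606.01321.
\bibitem[Kl]{Kl} S.~Kleiman, Geometry on Grassmannians and applications to splitting bundles and smoothing cycles, Publ.\ Math.\ IHES 36 (1969).
\bibitem[LV]{LV} B.~Lawrence and A.~Venkatesh, Diophantine problems and $p$-adic period mappings, Invent.\ Math.\ 221 (2020).
\bibitem[Ra]{Ra} M.~Raynaud, Courbes sur une vari\'et\'e ab\'elienne et points de torsion, Invent.\ Math.\ 71 (1983).
\bibitem[Sa1]{Sa1} M.~Saito, Admissible normal functions, J.\ Algebraic Geom.\ 5 (1996).
\bibitem[Sa2]{Sa2} M.~Saito, Normal functions and spread of zero locus, arXiv preprint, 2013.
\bibitem[Sch]{Sch} C.~Schnell, Complex analytic N\'eron models for arbitrary families of intermediate Jacobians, Invent.\ Math.\ 188 (2012).
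\bibitem[Vo]{Vo} C.~Voisin, Hodge theory and complex algebraic geometry II, Cambridge Univ.\ Press, 2003.
\end{thebibliography}
\end{document}
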